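\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ii}{\mathrm{i}}
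\newcommand{\hh}{\mathsf{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\defeq}{\coloneqq}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Unique continuation at singular points of harmonic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that strong unique continuation fails for energy minimizing harmonic maps. In every dimension $m\ge 3$ we construct a closed smooth target and two minimizers that have infinite order of contact at an isolated singularity and differ at every other point. Conversely, consider singular points where the scale-invariant gradient bound holds; for $m=3$ these are all the singular points of all minimizers. At such points we prove strong unique continuation for real analytic targets, and we find the optimal bound on the order of contact for smooth targets.
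\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A smooth harmonic map on a connected domain is determined by its Taylor series at one point. This is a theorem of Sampson \cite{Sampson}. It follows from Aronszajn's theorem \cite{Aronszajn}, and it needs no analyticity of the target.

The harmonic maps produced by the calculus of variations need not be smooth. By the work of Schoen and Uhlenbeck \cite{SU}, an energy minimizing map from a domain of $\R^m$ into a closed Riemannian manifold $N$ is smooth outside a closed set of dimension at most $m-3$. Such a set does not disconnect the domain, so two minimizers that agree on an open set agree everywhere. The strong form of the principle is a different matter: \emph{if two minimizers have infinite order of contact at a singular point, must they coincide?} To our knowledge this question has not been answered, even for isolated singularities in dimension three.

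The general linear theory does not decide it. We say that a smooth harmonic map $u:\B_\rho\setminus\{0\}\to N$, where $\B_\rho\subseteq\R^m$ and $m\ge3$, has a \emph{conical point} at the origin if
\begin{equation}\label{e:conical}
\sup_{\B_\rho\setminus\{0\}}|x|\,|\nabla u(x)|<\infty .
\end{equation}
For $m=3$, every point of every minimizer is of this kind, by \cite{SU} and a blow-up argument. The difference $w$ of two maps with a conical point satisfies
\[
|\Delta w|\le C|x|^{-1}|\nabla w|+C|x|^{-2}|w| .
\]
This inequality has the strong unique continuation property if the constant in the gradient term is small (see \cite{Regbaoui}). It does not have it in general, by examples of Wolff \cite{Wolff} and of Alinhac and Baouendi \cite{AB}. At a singular point, the $\eps$-regularity theorem prevents the quantity in \eqref{e:conical} from being small.

Positive results at singular points concern contact with a homogeneous model, or equations whose coefficients approach homogeneous ones at a summable rate. See \cite{AN,FFT} for linear equations, and Sz\'ekelyhidi \cite{Sze} for minimal hypersurfaces approaching a cylindrical cone. A harmonic map, however, may approach its tangent maps very slowly. If the target is only smooth, the tangent map need not even be unique, as shown by White \cite{White} and, for minimizers, by Hirsch \cite{Hirsch}.

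Our main result is that the answer to the question is negative. We call a function $\Lambda:[1,\infty)\to[1,\infty)$ \emph{subpolynomial} if $s^{-\eps}\Lambda(s)$ is bounded for every $\eps>0$.

\begin{thm}[Failure of strong unique continuation]\label{t:failure}
Let $m\ge3$. There exist a closed $C^\infty$ Riemannian manifold $N$, a radius $\rho>0$ and two energy minimizing maps $u_+,u_-:\B_\rho\subseteq\R^m\to N$, smooth away from the origin and with a conical point there, such that $u_+(x)\neq u_-(x)$ for every $x\ne0$ and
\begin{equation}\label{e:infinite}
\dist_N(u_+(x),u_-(x))=O(|x|^k)\quad\text{for every }k\in\mathbb N .
\end{equation}
Moreover, either one of the following can be arranged.
\begin{itemize}
\item[\rm(a)] For a prescribed subpolynomial function $\Lambda$, $\ \dist_N(u_+(x),u_-(x))\le |x|^{\Lambda(|\log|x||)}$.
\item[\rm(b)] The maps $u_\pm$ have a unique tangent map at the origin.
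\end{itemize}
\end{thm}

The domain is Euclidean, and $N$ is diffeomorphic to a product of two spheres. The second theorem shows that neither the regularity of the target nor the rate in (a) can be pushed further, in the following sense.

\begin{thm}[Bounds on the order of contact]\label{t:bounds}
Let $N$ be a closed $C^\infty$ Riemannian manifold, and let $u\not\equiv\tilde u$ be harmonic maps from $\B_\rho\setminus\{0\}$ to $N$ with a conical point at the origin. Then, for every $\eps>0$ and all sufficiently small $r$,
\begin{equation}\label{e:smooth}
\int_{\B_r}\dist_N^2(u,\tilde u)\ge r^{|\log r|^{\eps}} .
\end{equation}
If $N$ is real analytic, there is $k\in\mathbb N$ such that, for all sufficiently small $r$,
\begin{equation}\label{e:analytic}
\int_{\B_r}\dist_N^2(u,\tilde u)\ge r^{k}.
\end{equation}
\end{thm}

In dimension three this settles the question for all minimizers. Strong unique continuation holds at every point if the target is analytic. For smooth targets the order of contact at scale $r$ is subpolynomial in $|\log r|$, and it can exceed any given subpolynomial function.

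The exponent in \eqref{e:analytic} must depend on the two maps.

\begin{ex}
Let $p$ be a homogeneous harmonic polynomial of degree $d\ge1$. The maps $(x/|x|,1)$ and $(x/|x|,e^{\ii p(x)})$ minimize the energy into $\Sp^{m-1}\times\Sp^1$. Their target and tangent map do not depend on $d$, but they have contact of order $d$.
\end{ex}

\subsection{Outline of the proofs}
Write $x=e^{-s}\omega$ and regard a harmonic map as a path $s\mapsto u(s,\cdot)$ of maps on the sphere. Both theorems come from one principle: the frequency of the difference of two solutions can increase by about the \emph{length} of their paths, and by no more.

For Theorem \ref{t:bounds}, we show that the difference solves exactly a magnetic Schr\"odinger system, whose coefficients vary in $s$ no faster than the two paths move. We then use a frequency function in the spirit of Almgren \cite{Almgren} and Garofalo and Lin \cite{GL}; for magnetic operators see \cite{Kurata,FFT}. Finite length plays the role of the summability over dyadic scales required in \cite{KT}. For analytic targets the length is finite, by Simon's theorem \cite{Simon83}. For smooth targets we replace the \L ojasiewicz inequality by Yomdin's quantitative Sard theorem \cite{Yomdin} and find that the length grows subpolynomially.

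For Theorem \ref{t:failure}, we first find a bounded path of magnetic Laplacians on the sphere along which one nowhere vanishing eigenfunction climbs to infinity in the spectrum. Passing from each mode to the next is a classical device of Pli\'s \cite{Plis}, used also in \cite{Meshkov,Wolff,AB}. The coefficients cannot be prescribed here, since they have to be generated by the map itself. As in White's example, we therefore let some components of the map drift slowly along a curve of infinite length, and these components steer the magnetic field. (Nonunique tangent cones also appear, in a different problem, in the recent example \cite{OAI} on harmonic functions of polynomial growth.)

It remains to make the maps minimizing. The drifting part is calibrated by a weighted version of the null Lagrangian used for $x/|x|$ by Lin \cite{Lin}; see also \cite{BCL}. Because the drift is slow, the position $x$ is a \emph{smooth} function of the value of the map. Adding the Dirichlet integral of this function to the energy gives enough coercivity to absorb all the remaining terms.

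The two theorems are deduced in Section \ref{s:main} from the results of Parts \ref{p:one} and \ref{p:two}. The two Parts are independent, and in each of them the statements come first and the proofs are collected in the last section.

\subsection{Further questions}
We do not treat singular points where \eqref{e:conical} fails, which can occur for $m\ge4$.

\medskip\noindent\textbf{Question 1.} Does \eqref{e:analytic} hold at every singular point of a minimizer into a real analytic target? Our proof uses the finiteness of the length, which would imply uniqueness of the tangent map.

\medskip\noindent\textbf{Question 2.} Can a minimizer into a smooth target have infinite order of contact with its own tangent map without being homogeneous? By Remark \ref{r:homogeneous}, this cannot happen at a conical point.

\section{Notation, length and growth conditions}

We write $\Sp$ for the unit sphere of $\R^m$ and use the coordinates $x=e^{-s}\omega$, $\omega\in\Sp$, in which
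\[
|x|^2\Delta=\partial_s^2-(m-2)\partial_s+\Delta_\Sp .
\]
The energy of a map into a manifold with metric $g$ is $E_g(u)\defeq\int\sum_\alpha g(\partial_\alpha u,\partial_\alpha u)\,dx$. Constants $C$ may depend on all the fixed data, including the maps under consideration, but not on the scale.

\begin{defn}[Length]
Let $u:\B_1\setminus\{0\}\to N$ be harmonic with a conical point at the origin. For integers $j\ge2$ and for $s\ge 2$ we set
\[
\delta_j(u)\defeq\|\partial_su\|_{L^2([j-1,j+2]\times\Sp)},\qquad \bL_u(s)\defeq\sum_{2\le j\le s}\delta_j(u).
\]
\end{defn}

By \eqref{e:conical} and elliptic regularity, all derivatives of such a map are bounded on $[1,\infty)\times\Sp$. Its equation is invariant under translations in $s$, so $\partial_su$ solves a linear elliptic system with uniformly smooth coefficients. Hence
\begin{equation}\label{e:interior}
\|\partial_su\|_{C^2([j,j+1]\times\Sp)}\le C\delta_j(u)\le C .
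\end{equation}

A smooth function of $\theta\in[1,\infty)$, possibly depending also on $\omega\in\Sp$, is \emph{tempered} if it and each of its derivatives grow at most polynomially in $\theta$. It is \emph{rapidly decreasing} if it and each of its derivatives are $O(\theta^{-k})$ for every $k$. The product of a tempered and a rapidly decreasing function is rapidly decreasing. Primes on functions of $\theta$ denote derivatives in $\theta$. We shall use twice that there are smooth, nondecreasing, unbounded functions on a half-line that have bounded derivatives of all positive orders and grow as slowly as we wish.

\section{Proof of the main results}\label{s:main}

\subsection{Failure of strong unique continuation}
We prove Theorem \ref{t:failure}. In case (a), respectively (b), take the ladder of item (a), respectively (b), of Proposition \ref{p:ladders}. Take the clock of Lemma \ref{l:clock}, with $\Lambda\equiv1$ in case (b), and let $v_*$ be given by Proposition \ref{p:flat}. Theorem \ref{t:minimal} provides a Riemannian metric $g$ on
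\[
M=Z\times\Sp\times\DD,
\]
where $Z$ and $\DD$ are convex open subsets of Euclidean spaces. It also provides maps $u_\pm=(p_*,\pm v_*)$ on $\B_\rho$ that minimize $E_g$ among maps with the same trace and relatively compact image. By \eqref{e:pstar} and Proposition \ref{p:flat}, they are smooth away from the origin and satisfy \eqref{e:conical}.

We now close up the target. The $(Z\times\DD)$-components of $u_\pm$ take values in a compact convex set $\mathcal C\subseteq Z\times\DD$. Choose a smoothly embedded sphere $\Sigma\subseteq Z\times\DD\times\R$ of codimension one that contains $\mathcal C\times\{0\}$. Let $N\defeq\Sigma\times\Sp$, with the metric induced by the Riemannian product $(M,g)\times\R$. We regard $u_\pm$ as maps into $N$ with last coordinate zero, which does not change their energy. The projection $N\to M$ has compact image and does not increase energy. Therefore $u_\pm$ are energy minimizing into $N$.

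On each fibre $\{p\}\times\DD$ the metric $g$ is Euclidean. Hence, for $x\ne0$,
\[
0<\dist_N(u_+(x),u_-(x))\le 2|v_*(x)|,
\]
and \eqref{e:infinite} follows from Proposition \ref{p:flat}.

In case (a), the positive function $\nu$ of \eqref{e:nu} satisfies $\nu\ge\sqrt\mu-m\ge\theta-m$. So \eqref{e:decay} gives
\[
|v_*(x)|\le C(1+s)^C\exp\Big(-\frac s2\big(\theta(s/2)-m\big)\Big).
\]
By Lemma \ref{l:clock}, $\Lambda(s)\le\sqrt{\theta(s/2)}$ for large $s$. Thus $2|v_*(x)|\le e^{-s\Lambda(s)}$ for large $s$, and (a) holds after decreasing $\rho$.

In case (b), the curve $\gamma(\theta)$ in \eqref{e:pstar} has a limit $z_\infty$. Hence $u_\pm(rx)\to(z_\infty,x/|x|,0)$ as $r\searrow0$, and the tangent map is unique.\qed

\subsection{Bounds on the order of contact}
We prove Theorem \ref{t:bounds}. By scaling we may assume $\rho=1$. Set $\bL\defeq 1+\bL_u+\bL_{\tilde u}$. In view of Theorem \ref{t:length}, it suffices to show that
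\begin{equation}\label{e:general}
\int_{\B_r}\dist_N^2(u,\tilde u)\ge r^{C\bL(s)}\qquad\text{for }r=e^{-s},\ s\ge2 .
\end{equation}
Let $\bH,\bG,\bI$ and $\cG$ be as in Definition \ref{d:frequency}, and put
\[
\psi(s)\defeq \frac s2+\log\bG(s),\qquad\bar\psi(s)\defeq\sup_{s'\ge s}\psi(s').
\]
Since $\bG(s)=O(e^{-s})$, the function $\bar\psi$ is finite and locally Lipschitz. It equals $\psi$ on the closed set $\cG$ and is locally constant outside $\cG$. As $\psi'=\frac12-\bI$, Theorem \ref{t:frequency} gives $\bar\psi'\ge-C\bL$ almost everywhere. Since $\bL$ is nondecreasing,
\begin{equation}\label{e:psibar}
\bar\psi(s)\ge-Cs\,\bL(s)\qquad\text{for }s\ge2 .
\end{equation}
On the other hand, by item (i) of Proposition \ref{p:system} and H\"older's inequality,
\[
e^{\bar\psi(s)}\le\int_s^\infty e^{s'/2}\bH(s')\,ds'\le C\int_{\B_r}|x|^{-5/2}\dist_N^2(u,\tilde u)\le C\Big(\int_{\B_r}\dist_N^2(u,\tilde u)\Big)^{1/8}.
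\]
Here we used that $|x|^{-5/2}\in L^{8/7}(\B_1)$ and that $N$ has finite diameter. Together with \eqref{e:psibar}, this proves \eqref{e:general}.\qed

\begin{rem}\label{r:homogeneous}
Suppose that $\tilde u$ is homogeneous and that the integral in \eqref{e:general} is $O(r^k)$ for every $k$. Then $\bL_{\tilde u}=0$, and by interpolation $\delta_j(u)$ decays exponentially. So $\bL$ is bounded, and \eqref{e:general} forces $u\equiv\tilde u$ for any smooth target.
\end{rem}

\part{Construction of the examples}\label{p:one}

In this Part we construct a solution of a linear system that vanishes to infinite order at the origin. We then build a target in which this solution is a component of an energy minimizing map.

\section{Ladders of eigenfunctions}\label{s:ladders}

Let $K_1,\dots,K_n$ be Killing fields on $\Sp$ with $|K_b|\le1$. Let $\V\defeq\C^{2\times n}$, regarded as a real Euclidean space, with elements $v=(v_{jb})$, $j\in\{1,2\}$, $1\le b\le n$. For $t\in\R^2$ and $v:\Sp\to\V$ we set
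\[
(\cL_tv)_{jb}\defeq-\Delta_\Sp v_{jb}-2\ii\,t_jK_bv_{jb}.
\]

\begin{defn}[Ladder]
A \emph{ladder} consists of a choice of $K_1,\dots,K_n$ and of smooth maps $t:[1,\infty)\to\R^2$, $\mu:[1,\infty)\to[0,\infty)$ and $\Phi:[1,\infty)\times\Sp\to\V\setminus\{0\}$ such that:
\begin{itemize}
\item[(L1)] $t$ is bounded, $\mu(\theta)\to\infty$ as $\theta\to\infty$, and $\cL_{t(\theta)}\Phi(\theta,\cdot)=\mu(\theta)\Phi(\theta,\cdot)$;
\item[(L2)] $t$, $\mu$ and $\Phi$ are tempered, and each derivative of $\Phi$ is bounded pointwise by $|\Phi|$ times a polynomial in $\theta$.
\end{itemize}
\end{defn}

\begin{prop}[Existence of ladders]\label{p:ladders}
For every $m\ge3$:
\begin{itemize}
\item[\rm(a)] there is a ladder with $\mu(\theta)\ge\theta^2$;
\item[\rm(b)] there is a ladder for which $t(\theta)$ converges as $\theta\to\infty$.
\end{itemize}
\end{prop}

\section{The clock and a flat solution}\label{s:flat}

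From now on a ladder is fixed. We climb it with speed $d\theta/ds=\beta(\theta)$, chosen as follows.

\begin{lem}[Clock]\label{l:clock}
Let $\Lambda$ be subpolynomial. There is a rapidly decreasing $\beta:[1,\infty)\to(0,1]$ with the following properties. If $\mathsf s(\theta)\defeq\int_1^\theta\beta^{-1}$, then $e^{-\mathsf s}$ is rapidly decreasing, and the inverse function $s\mapsto\theta(s)$ of $\mathsf s$ satisfies $\Lambda(s)\le\sqrt{\theta(s/2)}$ for large $s$.
\end{lem}

Set $T\defeq1+\sup|t|$ and $c_0\defeq 2(m-1)T^2+1$, and let $\nu(\theta)$ be the positive solution of
\begin{equation}\label{e:nu}
\nu(\nu+m-2)=\mu+c_0 .
\end{equation}

\begin{prop}[Flat solution]\label{p:flat}
There are a rapidly decreasing field $Q(\theta,\omega)$ of real symmetric endomorphisms of $\V$ and a map $v_*\in C^\infty(\B_1;\V)$, vanishing to infinite order at the origin, such that for $x\neq0$ and $\theta=\theta(s)$
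\begin{gather}
\big(\partial_s^2-(m-2)\partial_s\big)v_*=\big(\cL_{t(\theta)}+c_0+Q(\theta,\omega)\big)v_*,\label{e:linear}\\
0<|v_*(x)|\le C(1+s)^C\exp\Big(-\int_0^s\nu(\theta(s'))\,ds'\Big).\label{e:decay}
\end{gather}
\end{prop}

\section{The target metric}\label{s:target}

For a small $\eps_0>0$, let
\[
Z\defeq(-\eps_0,\eps_0)\times(-T,T)^2,\qquad z=(z_0,\hat z)=(z_0,z_1,z_2).
\]
On $\{z_0>0\}$ we write $\theta=1/z_0$. A rapidly decreasing function of $\theta$, extended by zero to $\{z_0\le0\}$, is a smooth function of $z_0$. With this convention $Q$ is smooth on $Z\times\Sp$. Let $\gamma(\theta)\defeq(1/\theta,t(\theta))$. Then
\begin{align}
\Psi(z)&\defeq1+\frac2{m-1}\Big(\int_\theta^\infty\beta|\gamma'|^2-\beta(\theta)\,t'(\theta)\cdot\big(\hat z-t(\theta)\big)\Big),\label{e:Psi}\\
X(z,\omega)=(y,\xi)&\defeq e^{-\mathsf s(\theta)}\big(\omega,\ \hat z-t(\theta)\big)\in\R^m\times\R^2\label{e:X}
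\end{align}
are smooth as well, with $\Psi=1$ and $X=0$ on $\{z_0\le0\}$. We always take $\eps_0$ so small that $\Psi\ge\frac12$ and $|Q|\le1$. For small $\rho\in(0,1)$ we define on $\B_\rho\setminus\{0\}$
\begin{equation}\label{e:pstar}
p_*(x)\defeq\big(\gamma(\theta(s)),\omega\big)\in Z\times\Sp .
\end{equation}
This map has relatively compact image and $|\nabla p_*|\le C/|x|$, so it belongs to $W^{1,2}$. By construction,
\begin{equation}\label{e:Xstar}
X_*\defeq X\circ p_*=(x,0).
\end{equation}

\begin{prop}[Calibration of the base]\label{p:base}
Endow $Z\times\Sp$ with the metric
\[
g_0\defeq|dz|^2+\Big((m-2)\Psi+\frac{m-1}4|\nabla\Psi|^2\Big)|d\omega|^2 .
\]
Then $E_{g_0}(p_*)\le E_{g_0}(p)$ for every $p\in W^{1,2}(\B_\rho;Z\times\Sp)$ with the same trace and with relatively compact image.
\end{prop}

Let $\kappa_b$ be the $1$-form on $\Sp$ dual to $K_b$. On $Z\times\Sp\times\V$ consider the symmetric tensor
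\[
\hh[v,v]\defeq|dv|^2+2\sum_{j,b}z_j\,\kappa_b\,\im(\bar v_{jb}\,dv_{jb})+\frac1{m-1}\big\langle(c_0+Q)v,v\big\rangle|d\omega|^2 .
\]
It is a quadratic form in the pair $(v,dv)$, and we write $\hh[v,v']$ for its polarization. The middle term is at most $\frac12|dv|^2+2T^2|v|^2|d\omega|^2$ in absolute value. So the choice of $c_0$ gives
\begin{equation}\label{e:hpositive}
\hh[v,v]\ge\tfrac12|dv|^2\qquad\text{on }Z\times\Sp\times\V .
\end{equation}
Finally let $\sigma\defeq v_*\circ y:Z\times\Sp\to\V$. This map is smooth, and $\sigma\circ p_*=v_*$ by \eqref{e:Xstar}.

\begin{lem}[Factorization]\label{l:factor}
On $\B_1\times\R^2$ there are a $\V$-valued $1$-form $\mathsf a$, a $\V$-valued symmetric $2$-tensor $\mathsf b$ and a real symmetric $2$-tensor $\mathsf c$ such that
\[
\hh[\sigma,v]=\langle X^*\mathsf a,dv\rangle+\langle X^*\mathsf b,v\rangle,\qquad\hh[\sigma,\sigma]=X^*\mathsf c .
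\]
They are smooth, do not depend on $\eps_0$, and vanish to infinite order at the origin.
\end{lem}

\begin{thm}[Minimality]\label{t:minimal}
Let $\DD$ be the open unit ball of $\V$. If $\eps_0$, and then $\rho$, are small enough, then
\[
g\defeq g_0+|dX|^2+\hh[v,v]-\hh[\sigma,\sigma]
\]
is a smooth Riemannian metric on $M\defeq Z\times\Sp\times\DD$, and the maps $u_\pm\defeq(p_*,\pm v_*)$ have relatively compact image in $M$. Each of them minimizes $E_g$ among the maps in $W^{1,2}(\B_\rho;M)$ with the same trace and with relatively compact image.
\end{thm}

\section{Proofs of the results of Part \ref{p:one}}

\subsection{Proof of the results of Section \ref{s:ladders}}

\begin{proof}[Proof of Proposition \ref{p:ladders}]
\textbf{Step 1: joining a sequence of modes.} Suppose we are given $\bar t\ge0$ and smooth nowhere vanishing maps $Y_k:\Sp\to\C^n$, $k\ge0$, with
\[
-\Delta_\Sp Y_k=\lambda_kY_k,\qquad-\ii K_bY_{k,b}=q_kY_{k,b}\quad(1\le b\le n),\qquad q_k\ge1 .
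\]
Assume that $\mu_k\defeq\lambda_k+2\bar tq_k$ increases to infinity and that $\tau_k\defeq(\mu_{k+1}-\mu_k)/(2q_k)$ is bounded. Fix cutoff functions with values in $[0,1]$,
\[
\chi\in C_c^\infty\big((-\tfrac13,\tfrac43)\big),\quad\chi=1\text{ on }[0,1],\qquad
\chi_1\in C_c^\infty\big((\tfrac13,\tfrac53)\big),\quad\chi_1=1\text{ on }[\tfrac23,\tfrac43].
\]
For $j\in\{1,2\}$ define
\[
t_j(\theta)\defeq\bar t+\sum_{k\equiv j\ (\mathrm{mod}\ 2)}\tau_k\,\chi_1(\theta-k),\qquad
\Phi_{jb}(\theta,\omega)\defeq\sum_{k\equiv j\ (\mathrm{mod}\ 2)}\chi(\theta-k)\,Y_{k,b}(\omega).
\]
Let $k\equiv j$ and $\theta\in J_k\defeq(k-\frac13,k+\frac43)$. Only the $k$-th term of each sum can be nonzero. So the $j$-th row of $\Phi$ satisfies the eigenvalue equation in (L1), with eigenvalue
\[
\mu(\theta)\defeq\mu_k+(\mu_{k+1}-\mu_k)\chi_1(\theta-k).
\]
On $J_k\cap J_{k+1}$ the formulas for $k$ and for $k+1$ both give $\mu_{k+1}$. Hence $\mu$ is well defined and smooth. On $[k,k+1]$ we have $|\Phi|\ge|Y_k|>0$ and $\mu\ge\mu_k$. This proves (L1).

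\medskip\noindent\textbf{Step 2: proof of (a).} Take $n=m-1$, $\bar t=0$ and
\[
K_b\defeq\omega_m\partial_b-\omega_b\partial_m,\qquad Y_{k,b}\defeq(\omega_m+\ii\omega_b)^{k+1}.
\]
Then $q_k=k+1$, $\mu_k=(k+1)(k+m-1)$ and $\tau_k=(2k+m+1)/(2k+2)$. In particular $\mu(\theta)\ge\theta^2$, and $t,\mu$ are tempered. The function $\varrho\defeq\max_b|\omega_m+\ii\omega_b|$ takes values in $[(m-1)^{-1/2},1]$, and
\[
|Y_k|\ge\varrho^{k+1},\qquad|\nabla^lY_k|\le C_l(k+1)^l\varrho^{k+1-l}.
\]
Only $Y_{k-1}$, $Y_k$ and $Y_{k+1}$ occur in $\Phi$ for $\theta\in[k,k+1]$. Since $\varrho$ is bounded below, (L2) follows.

\medskip\noindent\textbf{Step 3: proof of (b).} Let $K\defeq\omega_1\partial_2-\omega_2\partial_1$. For $0\le q\le\ell$, let $Y^{\ell,q}$ be the restriction to $\Sp$ of the classical solid harmonic of degree $\ell$ and order $q$ in the variables $x_1,x_2,x_3$. Thus
\[
-\Delta_\Sp Y^{\ell,q}=\ell(\ell+m-2)Y^{\ell,q},\qquad-\ii KY^{\ell,q}=qY^{\ell,q}.
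\]
The zero set of $Y^{\ell,q}$ is algebraic and has positive codimension in $\Sp$. Therefore the algebraic set
\[
\big\{(\omega,R_1,\dots,R_m)\in\Sp\times SO(m)^m:\ Y^{\ell,q}(R_b\omega)=0\text{ for every }b\big\}
\]
has dimension at most $(m-1)+m(\dim SO(m)-1)$, and its projection to $SO(m)^m$ is a null set. We can thus fix $R_1,\dots,R_m$ such that none of the maps $(Y^{\ell,q}\circ R_b)_{b=1}^m$ has a zero. Let $n=m$ and let $K_b$ be the pull-back of $K$ by $R_b$.

Enumerate lexicographically the pairs $(\ell,q)$ with $\ell\ge1$ and $\ell/2\le q\le\ell$. Let $Y_k$ be the corresponding maps, and take $\bar t=2$. If $\ell$ does not change from $k$ to $k+1$, then $\mu_{k+1}-\mu_k=4$. If it changes from $\ell$ to $\ell+1$, then
\[
\mu_{k+1}-\mu_k=2\ell+m-1+4\lceil(\ell+1)/2\rceil-4\ell\in\{m+1,m+3\}.
\]
Hence Step 1 applies. Moreover $\tau_k\to0$, so $t(\theta)\to(2,2)$.

To obtain (L2) we reparametrize. Let $C_l$ bound $1/|\Phi|$ and the derivatives of order at most $l$ of $t,\mu,\Phi$ for $\theta\le l$. Choose a smooth, nondecreasing, unbounded $\varphi:[1,\infty)\to[1,\infty)$ with bounded derivatives, growing so slowly that $C_{\lceil\varphi(\theta)\rceil}\le\theta$ for large $\theta$. Composing $t,\mu,\Phi$ with $\varphi$ preserves (L1) and the limit of $t$, and it gives (L2).
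\end{proof}

\subsection{Proof of the results of Section \ref{s:flat}}

\begin{proof}[Proof of Lemma \ref{l:clock}]
Since $\Lambda$ is subpolynomial, there are $\theta_l\nearrow\infty$ such that $\Lambda(s)\le\sqrt\theta$ whenever $\theta\ge\theta_l$ and $1\le s\le2\theta^{1+l}$. Choose a smooth, nondecreasing, unbounded $k:[0,\infty)\to[0,\infty)$ with bounded derivatives, such that $k(\log\theta)\le l$ for $\theta\le\theta_{l+1}$. Set
\[
\beta(\theta)\defeq\theta^{-k(\log\theta)} .
\]
All derivatives of $\log\beta$ of positive order are bounded. Hence the derivatives of $\beta$ are $O(\beta)$, and $\beta$ is rapidly decreasing. For the same reason the derivatives of $\beta^{-1}$ are $O(\beta^{-1})$, and $\beta^{-1}\le C\mathsf s$ for $\theta\ge2$. So the $l$-th derivative of $e^{-\mathsf s}$ is $O(\mathsf s^le^{-\mathsf s})$ for $\theta\ge2$. As $\mathsf s\ge\theta-1$, the function $e^{-\mathsf s}$ is rapidly decreasing.

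Finally, for $\theta\in[\theta_l,\theta_{l+1}]$ we have $\mathsf s(\theta)\le\theta/\beta(\theta)\le\theta^{1+l}$. Thus $\Lambda(2\mathsf s(\theta))\le\sqrt\theta$ for large $\theta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:flat}]
Let $a(s)\defeq\exp(-\int_0^s\nu(\theta(s'))\,ds')$ and $v_*\defeq a(s)\Phi(\theta(s),\omega)$. Since $\theta(s)\le1+s$, the bounds \eqref{e:decay} hold. The function $\nu$ is tempered, so each derivative of $v_*$ in $x$ is bounded by $Ce^{Cs}a(s)$. Since $\nu\to\infty$, the map $v_*$ extends smoothly to the origin and vanishes there to infinite order.

Using $d\theta/ds=\beta$, (L1) and \eqref{e:nu}, we compute
\[
\big(\partial_s^2-(m-2)\partial_s-\cL_{t(\theta)}-c_0\big)v_*=a\,\beta\,\Xi,\qquad
\Xi\defeq(\beta\Phi')'-\nu'\Phi-(2\nu+m-2)\Phi' .
\]
By (L2), the maps $e\defeq\Phi/|\Phi|$ and $f\defeq\Xi/|\Phi|$ are tempered. Therefore
\[
Q\defeq\beta\,\big(f\otimes e+e\otimes f-\langle f,e\rangle\,e\otimes e\big)
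\]
is symmetric and rapidly decreasing. It satisfies $Q\Phi=\beta\,\Xi$, which is \eqref{e:linear}.
\end{proof}

\subsection{Proof of the results of Section \ref{s:target}}

\begin{proof}[Proof of Proposition \ref{p:base}]
Write $p=(z,\omega)$, so that here $\omega$ denotes a map from $\B_\rho$ to $\Sp$. Put
\[
\Omega\defeq(\partial_j\omega_i)_{ij},\qquad Y\defeq(\tr\Omega)\,\omega-\Omega\omega,\qquad U\defeq\Psi(z)\,\omega,
\]
and
\[
J(p)\defeq\sum_{i,j}\big(\partial_iU_i\,\partial_j\omega_j-\partial_jU_i\,\partial_i\omega_j\big)
=\Psi(z)\big((\tr\Omega)^2-\tr\Omega^2\big)+\nabla(\Psi\circ z)\cdot Y .
\]
This is a sum of $2\times2$ minors of the $W^{1,2}$ map $(U,\omega)$. Hence $\int J(p)=\int J(p_*)$.

Since $|\omega|=1$, the image of $\Omega$ lies in $\omega^\perp$. Set $b\defeq\Omega\omega$ and write the restriction of $\Omega$ to $\omega^\perp$ as $q\,\mathrm{Id}+S+A$, with $S$ symmetric and traceless and $A$ antisymmetric. Then
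\begin{align*}
(m-2)|\Omega|^2-\big((\tr\Omega)^2-\tr\Omega^2\big)&=(m-1)|S|^2+(m-3)|A|^2+(m-2)|b|^2,\\
(m-1)|\Omega|^2-|Y|^2&=(m-1)\big(|S|^2+|A|^2\big)+(m-2)|b|^2,\\
|\nabla z|^2+\tfrac14|\nabla\Psi|^2|Y|^2-\nabla(\Psi\circ z)\cdot Y&=\big|\nabla z-\tfrac12\nabla\Psi\otimes Y\big|^2 .
\end{align*}
Multiply the first line by $\Psi$ and the second by $\frac14|\nabla\Psi|^2$, and add all three. We find that $J(p)$ is at most the energy density of $p$.

It remains to check that equality holds for $p_*$. For $x/|x|$ the quantities $S$, $A$ and $b$ vanish, and $Y=(m-1)x/|x|^2$. So we only need $\partial_sz=-\frac{m-1}2\nabla\Psi(z)$ along $p_*$. Differentiating \eqref{e:Psi} at $z=\gamma(\theta)$, with $\partial_{z_0}=-\theta^2\partial_\theta$, we get
\[
\tfrac{m-1}2\,\nabla_{\hat z}\Psi=-\beta t',\qquad
\tfrac{m-1}2\,\partial_{z_0}\Psi=-\theta^2\big(-\beta|\gamma'|^2+\beta|t'|^2\big)=\beta\theta^{-2}.
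\]
Thus $-\frac{m-1}2\nabla\Psi(\gamma)=\beta\gamma'=\partial_sz$, as required.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:factor}]
On $\{z_0>0\}$ the map $X=(y,\xi)$ is inverted by
\[
\omega=y/|y|,\qquad\theta=\theta(-\log|y|),\qquad\hat z=t(\theta)+\xi/|y| .
\]
We substitute these formulas in $\hh[\sigma,v]$ and $\hh[\sigma,\sigma]$. This defines $\mathsf a,\mathsf b,\mathsf c$ for $0<|y|<1$ and $\xi\in\R^2$. Their coefficients are sums of terms, each containing a factor $v_*(y)$ or $\nabla v_*(y)$. The derivatives of the remaining factors are bounded by negative powers of $|y|$, locally uniformly in $\xi$. Since $v_*$ vanishes to infinite order at the origin, $\mathsf a,\mathsf b,\mathsf c$ extend smoothly across $\{y=0\}$ and vanish there to infinite order. On $\{z_0\le0\}$ we have $\sigma=0$, $d\sigma=0$ and $X=0$, so both sides of each identity are zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:minimal}]
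By \eqref{e:X}, the image of $X$ lies in a ball centred at the origin whose radius tends to zero with $\eps_0$. Let $\delta$ be the sum of the $C^1$ norms of $\mathsf a,\mathsf b,\mathsf c$ on this ball. By Lemma \ref{l:factor}, $\delta\to0$ as $\eps_0\to0$. For small $\eps_0$ we thus have $\hh[\sigma,\sigma]\le|dX|^2$ and $|\sigma|\le\frac12$. By \eqref{e:hpositive}, $g\ge g_0+\frac12|dv|^2$ is a Riemannian metric, and $u_\pm$ have relatively compact image. Since $v\mapsto-v$ is an isometry of $g$, it suffices to prove that $u_+$ is minimizing.

Let $u=(p,v)$ be a competitor and set
\[
\zeta\defeq X\circ p-X_*,\qquad\eta\defeq v-\sigma\circ p .
\]
Both maps belong to $W^{1,2}_0(\B_\rho)$, and $|\eta|\le2$. We write $\hh_p[\cdot,\cdot]$ for the trace of the pull-back of $\hh[\cdot,\cdot]$ along $p$. By \eqref{e:Xstar} the map $X_*$ is linear, so $\int|\nabla(X\circ p)|^2=\int|\nabla X_*|^2+\int|\nabla\zeta|^2$. Therefore
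\begin{align}
E_g(u)-E_g(u_+)&=E_{g_0}(p)-E_{g_0}(p_*)+\int|\nabla\zeta|^2+\int\hh_p[\eta,\eta]+2\int\hh_p[\sigma\circ p,\eta]\notag\\
&\ge\int|\nabla\zeta|^2+\frac12\int|\nabla\eta|^2+2\int\hh_p[\sigma\circ p,\eta],\label{e:expansion}
\end{align}
by Proposition \ref{p:base} and \eqref{e:hpositive}.

The last integral vanishes if $p$ is replaced by $p_*$, keeping the same $\eta$. Indeed, along $p_*$ we have $\hat z=t(\theta)$ and $|\nabla\omega|^2=(m-1)|x|^{-2}$, so
\[
\hh_{p_*}[v_*,\eta]=\langle\nabla v_*,\nabla\eta\rangle+\frac1{|x|^2}\Big(\sum_{j,b}t_j\im\big(\bar v_{*jb}K_b\eta_{jb}+\bar\eta_{jb}K_bv_{*jb}\big)+\langle(c_0+Q)v_*,\eta\rangle\Big).
\]
The fields $K_b$ are tangent to the spheres and divergence free, and $v_*$ vanishes to infinite order at the origin. Integrating by parts and using \eqref{e:linear}, we obtain
\begin{equation}\label{e:orthogonal}
\int\hh_{p_*}[v_*,\eta]=\int\frac1{|x|^2}\big\langle\big(-\partial_s^2+(m-2)\partial_s+\cL_{t(\theta)}+c_0+Q\big)v_*,\eta\big\rangle=0 .
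\end{equation}
By Lemma \ref{l:factor}, the dependence of $\hh_p[\sigma\circ p,\eta]$ on $p$ is only through $X\circ p=X_*+\zeta$. Since $|\nabla X_*|^2=m$,
\[
\big|\hh_p[\sigma\circ p,\eta]-\hh_{p_*}[v_*,\eta]\big|\le C\delta\Big(\big(|\zeta|+|\nabla\zeta|\big)\big(|\eta|+|\nabla\eta|\big)+|\eta|\,|\nabla\zeta|^2\Big),
\]
with $C$ depending only on the dimensions. Using \eqref{e:orthogonal}, the bound $|\eta|\le2$ and the Poincar\'e inequality, we conclude that
\[
\Big|\int\hh_p[\sigma\circ p,\eta]\Big|\le C\delta\int\big(|\nabla\zeta|^2+|\nabla\eta|^2\big).
\]
For small $\eps_0$, the right-hand side of \eqref{e:expansion} is therefore nonnegative.
\end{proof}

\part{Frequency and length}\label{p:two}

Throughout this Part, $N$ is a closed smooth Riemannian manifold, and $u\not\equiv\tilde u$ are harmonic maps from $\B_1\setminus\{0\}$ to $N$ with a conical point at the origin. We bound the frequency of their difference by their lengths, and then we bound the lengths. The symbols $\|\cdot\|$ and $(\cdot,\cdot)$ denote the norm and the scalar product of $L^2(\Sp)$.

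\section{The equation for the difference}\label{s:system}

\begin{prop}[Linear system]\label{p:system}
On $[1,\infty)\times\Sp$ there are a smooth map $W$ with values in some $\R^d$, a connection $D=d+A$ with $A$ antisymmetric, and a field $V$ of symmetric matrices, such that:
\begin{itemize}
\item[\rm(i)] $|W|$ is comparable to $e^{-(m-2)s/2}\dist_N(u,\tilde u)$, all derivatives of $W$ are $O(e^{-(m-2)s/2})$, and $A,V$ are bounded with all their derivatives;
\item[\rm(ii)] $D_s^2W=D_\Sp^*D_\Sp W+VW$, where $D_\Sp$ is the part of $D$ tangent to $\Sp$;
\item[\rm(iii)] if $F$ is the curvature of $D$ and $j\ge2$, then
\[
|F(\partial_s,\cdot)|+|D_sV|\le C\big(\delta_j(u)+\delta_j(\tilde u)\big)\quad\text{on }[j,j+1]\times\Sp .
\]
\end{itemize}
\end{prop}

Note that $u$ and $\tilde u$ are not assumed to be close to each other.

\section{The frequency function}\label{s:frequency}

\begin{defn}[Frequency]\label{d:frequency}
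For $s\ge2$ we set
\[
\bH(s)\defeq\|W(s,\cdot)\|^2,\qquad\bG(s)\defeq\int_s^\infty\bH,\qquad\bI(s)\defeq\frac{\bH(s)}{\bG(s)}=-(\log\bG)'(s).
\]
The set of \emph{good scales} is
\[
\cG\defeq\big\{s\ge2:\ \bG(s')\le e^{-(s'-s)/2}\bG(s)\text{ for every }s'\ge s\big\}.
\]
\end{defn}

The function $\bG$ is positive. Otherwise $u$ and $\tilde u$ would agree on an open set, and hence everywhere by \cite{Sampson}.

\begin{thm}[Frequency bound]\label{t:frequency}
For every $s\in\cG$, $\ \bI(s)\le C\big(1+\bL_u(s)+\bL_{\tilde u}(s)\big)$.
\end{thm}

\section{Growth of the length}\label{s:length}

\begin{thm}[Length bound]\label{t:length}
For every $\eps>0$, $\bL_u(s)=O(s^\eps)$. If $N$ is real analytic, $\bL_u$ is bounded.
\end{thm}

The analytic case is due to Simon \cite{Simon83}; we include it because one argument gives both. For $\phi:\Sp\to N$ let $\cE(\phi)\defeq\frac12\int_\Sp|\nabla\phi|^2$, and let $\tau(\phi)$ be the tension field. We use the following known results.

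\begin{itemize}
\item[(LS)] \emph{Lyapunov--Schmidt reduction} (\cite{Simon83}, \cite[Chapter 3]{Simon96}). Every smooth harmonic map $\phi_0:\Sp\to N$ has a $C^3$ neighbourhood $\mathcal U$ with the following property. There are a smooth function $f$ on a closed ball $B$ of a finite-dimensional space and a map $\Pi:\mathcal U\to B$ such that
\[
|\cE(\phi)-f(\Pi\phi)|\le C\|\tau(\phi)\|^2,\qquad|\nabla f(\Pi\phi)|\le C\|\tau(\phi)\|\qquad\text{for }\phi\in\mathcal U .
\]
These are the estimates that reduce the \L ojasiewicz--Simon inequality to finite dimensions, and they do not use analyticity. If $N$ is real analytic, that inequality states that $|\cE(\phi)-\cE(\phi_0)|\le C\|\tau(\phi)\|^{1+\alpha}$ near $\phi_0$, for some $\alpha\in(0,1]$.
\item[(QS)] \emph{Quantitative Sard theorem} (\cite{Yomdin}). Let $f$ be smooth on a closed finite-dimensional ball, and let $\eps>0$. For every $\delta\in(0,1]$, the set $f(\{|\nabla f|\le\delta\})$ can be covered by $C(f,\eps)\,\delta^{-\eps}$ intervals of length $\delta$.
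\end{itemize}

\section{Proofs of the results of Part \ref{p:two}}

\subsection{Proof of the results of Section \ref{s:system}}

\begin{proof}[Proof of Proposition \ref{p:system}]
Following Hamilton \cite{Hamilton}, we realize $N$ as a totally geodesic submanifold of $(\R^d,g)$ for a smooth metric $g$. To do so, embed $N$ in $\R^d$ and extend its metric so that, near $N$, it is invariant under the reflection in the fibres of a tubular neighbourhood. Then $u$ and $\tilde u$ are harmonic into $(\R^d,g)$. On the cylinder they are zeros of
\[
\mathcal M(u)_k\defeq\dv\big(g_{kj}(u)\nabla u^j\big)-(m-2)g_{kj}(u)\partial_su^j-\tfrac12\partial_kg_{ij}(u)\,\nabla u^i\cdot\nabla u^j ,
\]
where $\nabla$, $\dv$ and, below, $\Delta$ refer to the product metric. This is an Euler--Lagrange operator for the measure $e^{-(m-2)s}ds\,d\omega$. So its linearization at any map is formally self-adjoint for that measure.

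The difference $w\defeq\tilde u-u$ solves $\mathcal Pw=0$, where
\[
\mathcal P\defeq\int_0^1\mathcal M'(u+\lambda w)\,d\lambda=a\big(\Delta-(m-2)\partial_s\big)+b\cdot\nabla+c,\qquad a\defeq\int_0^1g(u+\lambda w)\,d\lambda .
\]
The matrix $a$ is symmetric and uniformly positive. In an orthonormal frame of the cylinder, the component $b_\alpha$ is linear in $(\partial_\alpha u,\partial_\alpha\tilde u)$, with coefficients that are smooth functions of $(u,\tilde u)$.

Set $W\defeq e^{-(m-2)s/2}a^{1/2}w$. Then $\tilde{\mathcal P}W=0$, where
\[
\tilde{\mathcal P}\defeq e^{-(m-2)s/2}a^{-1/2}\,\mathcal P\,a^{-1/2}e^{(m-2)s/2}=\Delta+2A\cdot\nabla+\tilde c .
\]
The conjugation cancels the drift $-(m-2)\partial_s$, so
\[
A_\alpha=a^{1/2}\partial_\alpha(a^{-1/2})+\tfrac12a^{-1/2}b_\alpha a^{-1/2}
\]
is again linear in $(\partial_\alpha u,\partial_\alpha\tilde u)$. The operator $\tilde{\mathcal P}$ is formally self-adjoint for $ds\,d\omega$, which forces each $A_\alpha$ to be antisymmetric. With $D=d+A$, the operator $V\defeq-D^*D-\tilde{\mathcal P}$ is self-adjoint and of order zero, so it is a field of symmetric matrices. This proves (ii). Item (i) follows from the bounds on the derivatives of $u$ and $\tilde u$.

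The coefficients $A$ and $V$ are smooth functions of $\omega$ and of the $2$-jets of $u$ and $\tilde u$, with no explicit dependence on $s$. By \eqref{e:interior}, their $s$-derivatives are bounded by $C(\delta_j(u)+\delta_j(\tilde u))$ on $[j,j+1]\times\Sp$. The same bound holds for $A_s$ and $\nabla A_s$, because $A_s$ is linear in $(\partial_su,\partial_s\tilde u)$. Since $F_{s\alpha}=\partial_sA_\alpha-\partial_\alpha A_s+[A_s,A_\alpha]$ and $D_sV=\partial_sV+[A_s,V]$, item (iii) follows.
\end{proof}

\subsection{Proof of the results of Section \ref{s:frequency}}

\begin{proof}[Proof of Theorem \ref{t:frequency}]
Write $\bar\delta_j\defeq\delta_j(u)+\delta_j(\tilde u)$. By item (i) of Proposition \ref{p:system}, there are no boundary terms at infinity in the computations below.

\medskip\noindent\textbf{Step 1: the derivative of the frequency.} Let
\[
\bP\defeq\|D_sW\|^2-\|D_\Sp W\|^2-(VW,W).
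\]
The equation for $W$ gives
\begin{equation}\label{e:identities}
\bH''=4\|D_sW\|^2-2\bP,\qquad
\bP'=-2\big(F(\partial_s,\cdot)W,D_\Sp W\big)-\big((D_sV)W,W\big).
\end{equation}
Hence
\[
\bG'(s)=2\int_s^\infty(W,D_sW),\qquad\bG''(s)=4\int_s^\infty\|D_sW\|^2-2\int_s^\infty\bP .
\]
By the Cauchy--Schwarz inequality, $(\bG')^2\le4\bG\int_s^\infty\|D_sW\|^2$. Therefore
\begin{equation}\label{e:Iprime}
\bI'(s)=\frac{(\bG')^2-\bG\bG''}{\bG^2}\le\frac2{\bG(s)}\int_s^\infty\bP\le\frac2{\bG(s)}\int_s^\infty(s'-s)\,|\bP'(s')|\,ds' .
\end{equation}

\medskip\noindent\textbf{Step 2: the error at a good scale.} Let $s\in\cG$, let $l\ge0$ be an integer and set $I_l\defeq[s+l,s+l+1]$. Choose a Lipschitz function $\chi$ supported in $[s+(l-1)_+,s+l+2]$, equal to $s'-s$ on $I_l$, and with $|\chi|+|\chi'|\le C(1+l)$. Testing the equation for $W$ with $\chi^2W$, we obtain
\[
\int_{I_l}(s'-s)^2\|DW\|^2\le C\int\big(\chi^2+\chi'^2\big)\bH\le C(1+l)^2e^{-l/2}\bG(s).
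\]
Also $\int_{I_l}\bH\le e^{-l/2}\bG(s)$. Let $k\defeq\lfloor s\rfloor$. By \eqref{e:identities} and item (iii) of Proposition \ref{p:system},
\[
\int_{I_l}(s'-s)|\bP'|\le C\big(\bar\delta_{k+l}+\bar\delta_{k+l+1}\big)(1+l)e^{-l/2}\bG(s).
\]
Summing over $l$ in \eqref{e:Iprime}, we find
\begin{equation}\label{e:almost}
\bI'(s)\le C\sum_{l\ge0}e^{-l/4}\bar\delta_{\lfloor s\rfloor+l}\qquad\text{for every }s\in\cG .
\end{equation}

\medskip\noindent\textbf{Step 3: integration.} Let $s\in\cG$; we may assume $\bI(s)>\frac12$. Let $s_1\in[2,s]$ be the smallest number such that $\bI\ge\frac12$ on $[s_1,s]$. Then $\bI(s_1)\le\max\{\frac12,\bI(2)\}$. The function $e^{s'/2}\bG(s')$ is nonincreasing on $[s_1,s]$, and $s\in\cG$, so $[s_1,s]\subseteq\cG$. We integrate \eqref{e:almost} over this interval. Since the $\bar\delta_j$ are bounded,
\[
\bI(s)\le C+C\sum_{l\ge0}e^{-l/4}\sum_{2\le k\le s}\bar\delta_{k+l}\le C+C\sum_{l\ge0}e^{-l/4}\big(\bL_u(s)+\bL_{\tilde u}(s)+l\big),
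\]
which proves the theorem.
\end{proof}

\subsection{Proof of the results of Section \ref{s:length}}

\begin{proof}[Proof of Theorem \ref{t:length}]
Write $u(s)\defeq u(s,\cdot)$ and $\delta_j\defeq\delta_j(u)$. The harmonic map equation reads
\begin{equation}\label{e:hm}
\nabla_s\partial_su-(m-2)\partial_su+\tau(u(s))=0 .
\end{equation}
It follows that the bounded function $\Theta(s)\defeq\cE(u(s))-\frac12\|\partial_su\|^2$ satisfies $\Theta'=-(m-2)\|\partial_su\|^2$. Thus the interval
\[
T_j\defeq\Theta([j-1,j+2])
\]
has length $(m-2)\delta_j^2$, and almost every real number lies in at most three of these intervals. In particular $\delta_j\to0$. By \eqref{e:hm} and \eqref{e:interior},
\begin{equation}\label{e:nearcritical}
\|\tau(u(j))\|\le C\delta_j,\qquad|\Theta-\cE(u(j))|\le C\delta_j^2\quad\text{on }[j-1,j+2].
\end{equation}
The sequence $u(j)$ is precompact in $C^\infty$, and its limit points form a compact set of harmonic maps. We cover this set by finitely many neighbourhoods as in (LS). They contain $u(j)$ for every $j\ge j_0$, and we may assume $\delta_j\le1$ for these $j$.

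For dyadic $\delta\in(0,1]$ let
\[
\mathcal J_\delta\defeq\{j\ge j_0:\ \delta/2<\delta_j\le\delta\},\qquad\mathcal A_\delta\defeq\bigcup_{j\in\mathcal J_\delta}T_j .
\]
The bounded overlap of the intervals $T_j$ gives
\begin{equation}\label{e:count}
\sum_{j\in\mathcal J_\delta}\delta_j\le\frac2\delta\sum_{j\in\mathcal J_\delta}\delta_j^2\le\frac C\delta\,|\mathcal A_\delta| .
\end{equation}
By \eqref{e:nearcritical} and (LS), every point of $\mathcal A_\delta$ is within $C\delta^2$ of $f(\{|\nabla f|\le C\delta\})$ for one of finitely many smooth functions $f$. So (QS) gives $|\mathcal A_\delta|\le C_\eps\delta^{1-\eps}$. The indices $j\le s$ with $\delta_j\le1/s$ contribute at most $1$ to $\bL_u(s)$. Summing \eqref{e:count} over the dyadic $\delta\in[1/s,1]$, we conclude that
\[
\bL_u(s)\le C+C_\eps\sum_{\delta\ge1/s}\delta^{-\eps}\le C_\eps s^\eps .
\]
If $N$ is real analytic, then \eqref{e:nearcritical} and the \L ojasiewicz--Simon inequality place $\mathcal A_\delta$ within $C\delta^{1+\alpha}$ of a fixed finite set. The right-hand side of \eqref{e:count} is then at most $C\delta^\alpha$, which is summable over all dyadic $\delta\le1$.
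\end{proof}

\end{document}
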